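\documentclass[11pt,a4paper]{article}

\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amsthm,amssymb,bm}
\usepackage{booktabs}
\usepackage{enumitem}
\usepackage[authoryear,square]{natbib}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\y}{\bm y}
\newcommand{\one}{\mathbf 1}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\Lo}{\mathrm{Lo}}
\newcommand{\Hi}{\mathrm{Hi}}
\newcommand{\tL}{\mathsf L}
\newcommand{\tH}{\mathsf H}
\DeclareMathOperator*{\argmax}{argmax}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{inftheorem}{Informal Theorem}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

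\title{Affiliation and the Complexity of\\ Symmetric First-Price Auctions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the computation of Bayes-Nash equilibria in symmetric first-price auctions with correlated information, and show that its complexity hinges on affiliation. In the Milgrom--Weber model, with affiliated signals, interdependent values and any number of bidders, we prove that a symmetric monotone equilibrium exists for every finite bidding space, and we give an FPTAS for computing one. For affiliated private values, we compute an $\eps$-equilibrium in time polynomial in $\log(1/\eps)$. Without affiliation, the problem is PPAD-complete for a \emph{constant} $\eps$, already for \emph{two} bidders whose values are i.i.d.\ draws from an unknown distribution. The hardness holds for continuous bids, for every sufficiently fine grid, and under every tie-breaking rule.
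\end{abstract}

\section{Introduction}\label{sec:intro}

In a first-price auction, the highest bidder receives the item and pays her bid. The format is used to sell oil leases, timber rights and online advertising. In all of these markets the bidders' information is correlated: firms survey the same tract, and advertisers observe the same user. What a bidder learns about the item therefore also tells her something about her competitors.

The theory of these auctions began with the independent values of \citet{V61}. Its standard treatment of correlation is the \emph{general symmetric model} of \citet{MW82}. There, bidders are ex ante identical, their signals satisfy a form of positive correlation called \emph{affiliation}, and each bidder's value may depend on all the signals. The model includes i.i.d.\ values, affiliated private values, and the common-value setting of \citet{W77}. When bids range over a continuum, its equilibrium is given by a formula. When bids come in discrete increments, ties occur with positive probability and no formula is available.

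The computational study of the auction was initiated by \citet{FGHLP23}. Recently, \citet{FGHK26} resolved the case of i.i.d.\ private values and discrete bids, with an algorithm that finds an $\eps$-equilibrium in time polynomial in $\log(1/\eps)$. They asked whether efficient algorithms exist for symmetric auctions beyond this case, and in particular for affiliated private values, where the best known result is a polynomial-time approximation scheme (PTAS) \citep{FGHK25}. On the negative side, \citet{CCCPS26} proved PPAD-hardness for general correlated priors. Their reduction uses an unbounded number of asymmetric bidders and a coarse bidding space, so it says nothing about symmetric auctions. We are thus led to the following question: \emph{``Which symmetric first-price auctions can be solved efficiently?''}

Our first result covers the whole Milgrom--Weber model.

\begin{inftheorem}\label{inf:pos}
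With affiliated signals and discrete bids, a symmetric monotone equilibrium always exists and admits a fully polynomial-time approximation scheme (FPTAS). If values are private, an $\eps$-equilibrium can be computed in time polynomial in $\log(1/\eps)$.
\end{inftheorem}

For interdependent values, the difficulty starts with existence. The standard approach relies on a single-crossing condition \citep{A01}, and \citet{RZ04} showed that ties can destroy this condition. We prove that they cannot do so in a symmetric auction.

Our second result shows that symmetry without affiliation is of no help. Consider the following small departure from the i.i.d.\ model. Nature selects a distribution $F_\theta$ at random from a known list, and the values are drawn i.i.d.\ from $F_\theta$. Each bidder sees her own value but not $\theta$. Such values are called \emph{conditionally i.i.d.}

\begin{inftheorem}\label{inf:neg}
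For two bidders with conditionally i.i.d.\ private values, computing an $\eps$-equilibrium is PPAD-complete for some constant $\eps>0$. This holds for continuous bids and for every sufficiently fine grid of bids.
\end{inftheorem}

The hardness applies to all equilibria, symmetric or not, and to every tie-breaking rule. It is therefore caused by the correlation itself, and it cannot be removed by refining the bids or by changing how ties are resolved.

\subsection{Our Setting, Results, and Techniques}\label{sec:results}

We consider $n$ symmetric bidders with continuously distributed signals. Following the literature, we call the auction a \emph{CFPA} if the bidding space is finite and a \emph{CCFPA} if it is $[0,1]$. Table~\ref{tab:results} summarizes the picture for the CFPA. Its last two complexity results hold for the CCFPA as well.

\begin{table}[ht]
\centering\small
\begin{tabular}{lll}
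\toprule
Values & Previously & This paper\\
\midrule
i.i.d., private & $\poly(\log(1/\eps))$ & \\
affiliated, private & PTAS & $\poly(\log(1/\eps))$ (Theorem~\ref{thm:apv})\\
affiliated, interdependent & -- & existence and FPTAS (Theorem~\ref{thm:mw})\\
conditionally i.i.d., private & -- & PPAD-complete for $n=2$, constant $\eps$ (Theorem~\ref{thm:hard})\\
\bottomrule
\end{tabular}
\caption{Computing an $\eps$-equilibrium of a symmetric CFPA.}\label{tab:results}
\end{table}

\subsubsection{Algorithms under Affiliation.}

Our algorithms only query two quantities: the probability of winning with a bid, and the expected value that is won. They need neither a positive density nor beliefs that vary continuously over the whole signal space.

\paragraph{Overview of our techniques for the algorithms.}
The central step is a single-crossing lemma (Lemma~\ref{lem:sc}). A bidder who raises her bid wins some ties that she previously lost. Because of the winner's curse, some of these additional wins are harmful, so her gain is not monotone in the opponents' signals and affiliation does not apply directly. Symmetry lets us index the ties by a single number, namely how many opponents take part in them. We show that, along this number, the gain crosses its own mean only once, and that this is enough. The lemma yields existence. It also reduces the equilibrium conditions to constraints between neighbouring bids, which we solve by dynamic programming.

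For private values we use the top-down search of \citet{FGHK26}. Correlation creates a new obstacle. A bidder may be almost indifferent between two bids only because she expects both to lose, while a bidder with a \emph{lower} value strongly prefers the higher one. Approximate indifference at the jump points then does not imply approximate equilibrium. We overcome this by adding to each bid a tiny fictitious chance of winning, which grows geometrically with the bid.

\subsubsection{Hardness Results.}

Besides Informal Theorem~\ref{inf:neg}, we settle a second question of \citet{FGHK26}. They suspected that exponentially accurate equilibria of the i.i.d.\ CCFPA are PPAD-hard to compute when the cdf is given by a circuit. A short argument shows that this problem is in fact \#P-hard (Theorem~\ref{thm:sharp}).

\paragraph{Overview of our techniques for the PPAD-hardness.}
We encode a circuit in the \emph{types} of the two bidders. Two anchor types, which almost always meet their own kind, create two price levels. Every other type bids near one of these levels, and its choice is a bit. Within a level, the types overbid each other in a way that we cannot describe explicitly. However, a type that meets the anchors more often finds overbidding more expensive, so it loses almost all of these contests. The prior thus induces a priority order among the types, whatever the actual tie-breaking rule is. Three priority classes suffice to pass a bit forward with negligible backward influence. Finally, competition between the two copies of a type forces both bidders to encode the same bit.

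\subsection{Related Work and Discussion}

PPAD-hardness was shown for subjective priors by \citet{FGHLP23,FGHK24}, for a trilateral tie-breaking rule by \citet{CP23}, and for correlated priors with constant $\eps$ by \citet{CCCPS26}. All of these reductions use an unbounded number of asymmetric bidders and a small set of bids. \citet{FGHK25} proved that deciding the existence of pure equilibria is NP-hard for discrete correlated values. They also gave a PTAS for affiliated private values when the bidders are \emph{either} symmetric \emph{or} constant in number. Our hardness result shows that affiliation cannot be dropped from that theorem even when both conditions hold. Using weights of different magnitudes to suppress backward influence is an idea from \citep{FGHK25,CCCPS26}. The overbidding among our types resembles the price competition on networks of \citet{BLN13}.

Our existence proof uses the fixed-point argument of \citet{A01}. For symmetric affiliated \emph{private} values with piecewise-constant densities, existence is shown in \citep{FGHK25}. \citet{RZ04} proved single crossing for interdependent values in the absence of ties, and deduced existence for continuous bids by giving different bidders disjoint grids. The partition in Step~2 of Lemma~\ref{lem:sc} is theirs. The treatment of ties in Step~1 is, to our knowledge, new. Searching backwards from the top of the value space is a classical numerical method \citep{MMRS94}; the three-branch version that we build on is due to \citet{FGHK26}. Our dynamic program is in the spirit of \citet{KLS01}.

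\section{Preliminaries}\label{sec:prelims}

We write $[n]=\{1,\dots,n\}$ and $a^+=\max\{a,0\}$. The symbols $\wedge,\vee$ denote the coordinatewise minimum and maximum. Lipschitz constants refer to the max-norm.

\subsection{Symmetric Auctions}

There are $n\ge2$ bidders; let $d=n-1$. Each bidder observes a \emph{signal} $x\in[0,1]$. Given $x$, the signals $\y\in[0,1]^d$ of her opponents have density $f(\y\mid x)$, and her \emph{value} is $v(x,\y)\in[0,1]$. Both functions are measurable, common to all bidders, and symmetric in the coordinates of $\y$. Values are \emph{private} if $v(x,\y)=x$. Bids come from a set $B\subseteq[0,1]$ that contains $0$. The highest bidder gets her value minus her bid, the others get $0$, and ties are broken uniformly at random.

A \emph{Milgrom--Weber auction} is one in which $v$ is nondecreasing in every argument and the signals are \emph{affiliated}:
\begin{equation}\label{eq:aff}
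f(\y\mid x)\,f(\y'\mid x')\le f(\y\wedge\y'\mid x)\,f(\y\vee\y'\mid x')\qquad\text{for all }x\le x'\text{ and all }\y,\y'.
\end{equation}
We take $f(\cdot\mid x)$ to be specified for every $x$. Signals in a gap of the support can be given the beliefs of an adjacent signal, which preserves \eqref{eq:aff}.

\begin{definition}[$\eps$-BNE]
A profile of strategies $\beta_i:[0,1]\to B$ is an \emph{$\eps$-approximate Bayes-Nash equilibrium} ($\eps$-BNE) if, for every bidder $i$ and almost every signal $x$, the bid $\beta_i(x)$ maximizes her expected utility given $x$ up to an additive $\eps$. It is \emph{exact} if $\eps=0$, \emph{symmetric} if all $\beta_i$ coincide, and \emph{monotone} if they are nondecreasing. For private values, it is \emph{non-overbidding} if $\beta_i(x)\le x$ for all $i$ and $x$.
\end{definition}

\subsection{Bidding Space}

In the CFPA the bids are $0=b_1<\dots<b_m<1$, and we set $b_{m+1}=1$. A monotone strategy is given by \emph{jump points} $0=s_0\le\dots\le s_m=1$, with bid $b_j$ placed on $(s_{j-1},s_j]$. The bid $b_j$ is \emph{used} if $s_{j-1}<s_j$. For $p\le q$, let
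\[
w_{p,q}(\y)=\frac{\one[\max_\ell y_\ell\le q]}{1+|\{\ell:y_\ell>p\}|}.
\]
This is the chance of winning with a bid that beats the signals up to $p$ and ties with those in $(p,q]$. Define
\[
W(x;p,q)=\int w_{p,q}(\y)f(\y\mid x)\dd\y,\qquad V(x;p,q)=\int v(x,\y)\,w_{p,q}(\y)f(\y\mid x)\dd\y,
\]
and $u(x;p,q,b)=V(x;p,q)-b\,W(x;p,q)$. When the opponents use jump points $\bm s$, the utility of bid $b_j$ at signal $x$ is
\[
u_j(x)=u(x;s_{j-1},s_j,b_j).
\]
Note that $u_1\ge0$, because $b_1=0$.

\subsection{Distribution Representation}\label{sec:rep}

\noindent\textbf{Black-box (Oracle) Model:} We are given breakpoints $0=t_0<\dots<t_r=1$, which define \emph{cells} $[0,t_1],(t_1,t_2],\dots,(t_{r-1},1]$, a number $L\ge1$, and oracles for $W$ and $V$. Both functions are $L$-Lipschitz in $(x,p,q)$ as long as $x$ stays in one cell. Our queries have polynomially many bits, so the query bounds become time bounds whenever the oracles run in polynomial time. For i.i.d.\ private values with cdf $F$ we have $W(x;p,q)=\frac1n\sum_{\ell=0}^{d}F(p)^\ell F(q)^{d-\ell}$. Hence this model contains the black-box and white-box models in which \citet{FGHK26} solve the CFPA.

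\medskip\noindent\textbf{Explicit Model:} As in \citep{FGHK25}, the joint density is piecewise constant. It is given as a weighted list of rational boxes, each standing for itself and its permuted copies. The values are either private or constant on products of cells; in the latter case, the product of $v$ and the density is listed in the same way, permuting only the opponents. The breakpoints are the endpoints of the boxes. Since $1/(1+K)=\int_0^1\lambda^K\dd\lambda$, the integral of $w_{p,q}$ over a box $\prod_\ell I_\ell$ equals
\[
\int_0^1\prod_\ell\bigl(|I_\ell\cap[0,p]|+\lambda\,|I_\ell\cap(p,q]|\bigr)\dd\lambda .
\]
So both oracles run in polynomial time. The conditional density of one opponent's signal is constant on each cell. Hence $L=O(n/\min_c(t_c-t_{c-1}))$, and relabelling the signals so that all cells have equal length gives $L=O(nr)$.

\section{The Milgrom--Weber Model}\label{sec:mw}

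In this section we prove the following theorem.

\begin{theorem}\label{thm:mw}
Every Milgrom--Weber CFPA has an exact symmetric monotone BNE. A symmetric monotone $\eps$-BNE can be computed
\begin{itemize}
\item with $\poly(m,r,L,1/\eps)$ queries and operations in the black-box model,
\item in time polynomial in $1/\eps$ and the input size in the explicit model.
\end{itemize}
The same bounds, without $m$, hold for computing a symmetric monotone $\eps$-BNE of the CCFPA.
\end{theorem}

\paragraph{High-level Overview.} We first prove single crossing for positive densities. We then obtain an equilibrium that satisfies a family of weak inequalities. These survive both the passage to general densities and rounding to a grid, and the algorithm searches for a grid solution to them.

\subsection{Useful Notation}

We rely on the four functions theorem.

\begin{theorem}[{\citealp[Theorem~2.1]{KR80}}]\label{thm:four}
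If nonnegative integrable functions on $[0,1]^d$ satisfy $g_1(\y)g_2(\y')\le g_3(\y\wedge\y')g_4(\y\vee\y')$ for all $\y,\y'$, then $\int g_1\int g_2\le\int g_3\int g_4$.
\end{theorem}

Write $g\preceq g'$ if $g(\y)g'(\y')\le g(\y\wedge\y')g'(\y\vee\y')$ for all $\y,\y'$. Such relations can be multiplied together. Let $\E_g$ denote expectation under the density proportional to $g$. Then
\begin{equation}\label{eq:mlr}
g\preceq g'\quad\Longrightarrow\quad\E_g[h]\le\E_{g'}[h]\quad\text{for every bounded nondecreasing }h,
\end{equation}
as we may assume $h\ge0$ and apply Theorem~\ref{thm:four} to $(hg,g',g,hg')$. For $J\subseteq[d]$, let $C_J(t)$ be the set of $\y$ with $\{\ell:y_\ell>t\}=J$. Clearly $\one_{C_J(t)}\preceq\one_{C_{J'}(t)}$ whenever $J\subseteq J'$.

\begin{lemma}\label{lem:w}
Let $p\le q\le p'\le q'$, $w=w_{p,q}$ and $w'=w_{p',q'}$. Then $w\preceq w$ and $w\preceq w'$. Moreover, $w'=1$ on $[0,q]^d$.
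\end{lemma}

\begin{proof}
Let $K(\y)=|\{\ell:y_\ell>p\}|$. The numbers $K(\y\wedge\y')$ and $K(\y\vee\y')$ have the same sum as $K(\y)$ and $K(\y')$, and they are at least as far apart. This gives $w\preceq w$. If $w(\y)>0$, then all coordinates of $\y$ are at most $p'$, so $w'(\y\vee\y')=w'(\y')$ and $w'(\y)=1$. Since $w$ is nonincreasing, $w\preceq w'$ follows.
\end{proof}

\subsection{Single Crossing in the Presence of Ties}

\begin{lemma}[Single Crossing]\label{lem:sc}
Assume $f>0$. Let $p\le q\le p'\le q'$ with $q'>0$, and let $b,b'$ be real numbers. Write $u(x)=u(x;p,q,b)$ and $u'(x)=u(x;p',q',b')$. Then
\[
G(x)=\frac{u'(x)-u(x)^+}{W(x;p',q')}
\]
satisfies $G(x)\le G(x')$ for all $x<x'$. The inequality is strict if $u(x)<0\le u(x')$.
\end{lemma}

\begin{proof}
Let $w,w'$ be as in Lemma~\ref{lem:w}. Let $\mu$ and $\mu'$ be the densities proportional to $w'f(\cdot\mid x)$ and $w'f(\cdot\mid x')$. Then $\mu\preceq\mu$ and $\mu\preceq\mu'$. If $q=0$, then $u\equiv0$ and the claim follows from \eqref{eq:mlr} and the monotonicity of $v$. So assume $q>0$.

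Suppose first that $u(x)\ge0$. Applying \eqref{eq:mlr} to $wf(\cdot\mid x)\preceq wf(\cdot\mid x')$ gives $u(x')\ge0$. Put $z(\y)=v(x,\y)-b$ and $h=(1-w)z$. Since $w=ww'$ and $v(x',\cdot)\ge v(x,\cdot)$,
\[
G(x)=\E_\mu[h]-(b'-b)\qquad\text{and}\qquad G(x')\ge\E_{\mu'}[h]-(b'-b).
\]
It suffices to show that $\E_{\mu'}[h]\ge\E_\mu[h]$, although $h$ need not be monotone. Let $h_J$ and $h'_J$ be the means of $h$ given $C_J(q)$, under $\mu$ and $\mu'$ respectively.

\medskip\noindent\textbf{Step 1: $h'_\emptyset\ge h_\emptyset$.} Condition throughout on $C_\emptyset(q)=[0,q]^d$. On this set $w=1/(1+K)$, where $K=|\{\ell:y_\ell>p\}|$. Let $P_K$ be the probability of the count $K$ under $\mu$, and let $z_K$ be the mean of $z$ given $K$. Define $P'_K$ and $z'_K$ in the same way under $\mu'$. We only consider counts of positive probability, which are the same for both densities.

By symmetry, $z_K$ is also the mean of $z$ given $C_I(p)$, for any set $I$ of size $K$. Hence \eqref{eq:mlr} shows that $z_K$ is nondecreasing in $K$ and that $z'_K\ge z_K$. For $I\subset I'$, Theorem~\ref{thm:four} applies to
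\[
\bigl(\mu\one_{C_{I'}(p)},\ \mu'\one_{C_I(p)},\ \mu\one_{C_I(p)},\ \mu'\one_{C_{I'}(p)}\bigr),
\]
and shows that $P'_K/P_K$ is nondecreasing in $K$.

The assumption $u(x)\ge0$ says that
\begin{equation}\label{eq:ir}
\sum_K P_K\,\frac{z_K}{K+1}\ge0 .
\end{equation}
Let $K_0$ be the least count with $z_{K_0}\ge0$, and put $a_K=Kz_K/(K+1)$. Since $(K-K_0)z_K\ge0$ for every $K$,
\[
h_\emptyset=\sum_KP_Ka_K\ge K_0\sum_KP_K\frac{z_K}{K+1}\ge0 .
\]
The sequence $a_K$ is nonpositive before $K_0$, and it is nonnegative and nondecreasing from $K_0$ on. So there is a count $K_1$ such that $a_K\le h_\emptyset$ for $K<K_1$ and $a_K\ge h_\emptyset$ for $K\ge K_1$. Therefore
\[
h'_\emptyset-h_\emptyset\ge\sum_KP'_K(a_K-h_\emptyset)\ge\frac{P'_{K_1}}{P_{K_1}}\sum_KP_K(a_K-h_\emptyset)=0 .
\]

\noindent\textbf{Step 2: the other sets $C_J(q)$.} If $q'=q$, these have probability zero and we are done. Otherwise they all have positive probability. For $J\ne\emptyset$ we have $h=z$ on $C_J(q)$, so $h'_J\ge h_J$ by \eqref{eq:mlr}. Also by \eqref{eq:mlr}, the mean $\E_\mu[z\mid C_J(q)]$ is nondecreasing in $J$ with respect to inclusion. By \eqref{eq:ir}, $h_\emptyset\le\E_\mu[z\mid C_\emptyset(q)]$. Hence the function that equals $h_J$ on $C_J(q)$ is nondecreasing, and one more application of \eqref{eq:mlr} gives
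\[
\E_{\mu'}[h]\ge\sum_J\mu'(C_J(q))\,h_J\ge\sum_J\mu(C_J(q))\,h_J=\E_\mu[h].
\]

Finally, suppose that $u(x)<0$. Lower $b$ until $u(x)=0$, and let $\tilde u,\tilde G$ be the resulting functions. By the previous case, $G(x)=\tilde G(x)\le\tilde G(x')$ and $\tilde u(x')\ge0$. Since $\tilde u(x')>u(x')$, we get $\tilde G(x')\le G(x')$, strictly so if $u(x')\ge0$.
\end{proof}

\subsection{Existence of an Equilibrium}

\begin{proposition}\label{prop:exist}
In every Milgrom--Weber CFPA there are jump points $\bm s$ and a set $S\subseteq[m]$, containing the indices of all used bids, such that for every $j\in S$:
\begin{enumerate}[label=(\alph*)]
\item if $x>s_{j-1}$, then $u_j(x)\ge0$ and $u_j(x)\ge u_k(x)$ for all $k<j$;
\item if $x<s_j$, then $u_k(x)\le u_j(x)^+$ for all $k>j$.
\end{enumerate}
In particular, $\bm s$ is an exact BNE.
\end{proposition}

\begin{proof}
Assume first that $f>0$. Fix the opponents' jump points $\bm s$ and let $A(x)=\argmax_ju_j(x)$. We claim that
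\begin{equation}\label{eq:sso}
x<x',\ \ j<k,\ \ k\in A(x),\ \ j\in A(x')\quad\Longrightarrow\quad j\in A(x),\ \ k\in A(x').
\end{equation}
If $s_k=0$, both bids have utility zero and this is clear. Otherwise apply Lemma~\ref{lem:sc} to $u_j$ and $u_k$. Optimal utilities are nonnegative, so $G(x)\ge0\ge G(x')$, and both are zero. The strictness statement then gives $u_j(x)\ge0$. Thus $u_j=u_k$ at both $x$ and $x'$, which proves \eqref{eq:sso}.

We now follow \citet{A01}. Let $\Gamma(\bm s)$ be the set of jump point vectors whose strategy is optimal at Lebesgue-almost every $x$. It is nonempty, because $\max A(x)$ is nondecreasing by \eqref{eq:sso}. Its graph is closed, because the regret integrated over $x$ is continuous in both vectors by dominated convergence.

To see that $\Gamma(\bm s)$ is convex, consider a convex combination of two of its elements. Let $x$ be an interior point of the $j$th interval of the combination, at which both elements are optimal. One of them bids at most $b_j$ at $x$ and one bids at least $b_j$, so $A(x)$ contains indices $k\le j\le k'$. One of them uses $b_j$, so $j\in A(\tilde x)$ for some $\tilde x\ne x$. Then \eqref{eq:sso} gives $j\in A(x)$, using $k$ if $\tilde x<x$ and $k'$ if $\tilde x>x$.

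Kakutani's theorem yields $\bm s\in\Gamma(\bm s)$. Let $S$ index the used bids. If $j\in S$ and $x>s_{j-1}$, then $b_j$ is optimal at some signal below $x$, and (a) follows from Lemma~\ref{lem:sc} (it is trivial for $j=1$). If $x<s_j$, then $b_j$ is optimal at some signal above $x$, and (b) follows in the same way.

For general $f$, let $\phi_\sigma(\cdot,z)$ be the density on $[0,1]$ proportional to $y\mapsto e^{-(y-z)^2/\sigma^2}$, and put
\[
f_\sigma(\y\mid x)=\int f(\bm z\mid x)\prod_\ell\phi_\sigma(y_\ell,z_\ell)\dd\bm z .
\]
This density is positive and symmetric. Since $\phi_\sigma$ is log-supermodular, Theorem~\ref{thm:four} shows that $f_\sigma$ satisfies \eqref{eq:aff}. For every $x$ it converges to $f(\cdot\mid x)$ in $L^1$ as $\sigma\to0$. The argument above did not use a common prior, so it gives a solution for each $f_\sigma$. Take a sequence $\sigma\to0$ along which the jump points converge and $S$ is constant. Every $u_j(x)$ converges, so (a) and (b) hold in the limit.
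\end{proof}

\subsection{The Approximation Scheme}

\begin{proof}[Proof of Theorem~\ref{thm:mw}]
Existence is Proposition~\ref{prop:exist}. For the algorithm, let $\gamma=\eps/(2m+2)$. Take a grid of mesh at most $\gamma/(2L)$ that contains the breakpoints; it has $O(r+mL/\eps)$ points. Moving $p$ and $q$ by at most the mesh, and $x$ within a grid interval, changes $u(x;p,q,b)$ by at most $\gamma$. We call the midpoints of the grid intervals \emph{test signals}.

For a triple $a=(j,p,q)$ with grid points $p\le q$, write $u_a(x)=u(x;p,q,b_j)$. We build a directed acyclic graph.
\begin{itemize}
\item The \emph{nodes} are the triples with $u_a(x)\ge-2\gamma$ for all test signals $x>p$.
\item A node $a=(j,p,q)$ \emph{resists} a triple $c$ with a lower bid if $u_c(x)\le u_a(x)+2\gamma$ for all test signals $x>p$. It resists a triple $c$ with a higher bid if $u_c(x)\le u_a(x)^++2\gamma$ for all test signals $x<q$.
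\item There is an \emph{edge} from $(j,p,q)$ to $(j',q,q')$, for $j<j'$, if each of these nodes resists the other and resists all $(k,q,q)$ with $j<k<j'$.
\item The \emph{initial} nodes are those with $p=0$. The \emph{final} nodes are the nodes $(j,p,1)$ that resist all $(k,1,1)$ with $k>j$.
\end{itemize}
The algorithm finds a path from an initial node to a final node. It outputs the strategy that bids $b_j$ on $(p,q]$ for each node $(j,p,q)$ of the path. This takes $\poly(m,r,L,1/\eps)$ steps, and in the explicit model we can take $L=O(nr)$.

\emph{A path exists.} Round the jump points of Proposition~\ref{prop:exist} down to the grid, and take the triples indexed by $S$. A test signal below the rounded $s_j$ is below $s_j$. A test signal above the rounded $s_{j-1}$ shares its grid interval with a signal above $s_{j-1}$. So (a) and (b) give all the required inequalities.

\emph{Every path is an $\eps$-BNE.} Let $x$ be a test signal in the interval of a node $a$ of the path. Chaining the inequalities along the path shows that every lower bid has utility at most $u_a(x)+2m\gamma$; here the bids below the initial node have utility $0$. In the same way, every higher bid has utility at most $u_a(x)^++2(m-1)\gamma\le u_a(x)+2m\gamma$. Passing to any other signal of the same grid interval costs at most $2\gamma$.

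For the CCFPA, compute an $\eps/2$-BNE for the bids $\{0,1/N,\dots,1-1/N\}$, with $N=\lceil2/\eps\rceil$. A bid above $b_m$ earns at most $1/N$. A bid $b\in(b_j,b_{j+1})$ with $j<m$ earns $u(x;s_j,s_j,b)$. By Lemma~\ref{lem:w} and \eqref{eq:mlr}, the bid $b_{j+1}$ wins at least as often as $b$, and its expected value conditional on winning is at least as large. So if $b$ earns a positive amount, this amount is at most $u_{j+1}(x)+1/N$.
\end{proof}

\section{Affiliated Private Values}\label{sec:apv}

For private values we obtain exponentially small error. Let $\alpha$ be the least distance between distinct points of $B\cup\{t_0,\dots,t_r\}$.

\begin{theorem}\label{thm:apv}
In a symmetric CFPA with affiliated private values, a symmetric, monotone and non-overbidding $\eps$-BNE can be computed
\begin{itemize}
\item with $\poly(m,r,\log L,\log(1/\alpha),\log(1/\eps))$ queries and operations in the black-box model,
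\item in time polynomial in $\log(1/\eps)$ and the input size in the explicit model.
\end{itemize}
\end{theorem}

\paragraph{High-level Overview.} As in \citep{FGHK26}, we guess the utility at the highest value, derive the jump points from the top down, and adjust the guess until $s_0$ is just above $0$. We do this for perturbed utilities that slightly favour higher bids. At a jump point, the true utilities then \emph{strictly} favour the lower bid. This strict preference carries over to all lower values, however small the winning probabilities are.

\subsection{Useful Notation and Preprocessing}

For $x\le x'$ and $p\le q\le p'\le q'$, we have:
\begin{enumerate}[label=(P\arabic*),leftmargin=*]
\item $0\le W(x;p,q)\le W(x;p',q')\le1$, and $W(x;p,q)$ is nondecreasing in $p$;
\item $W(x';p,q)\le W(x;p,q)$;
\item $W(x';p,q)\,W(x;p',q')\le W(x;p,q)\,W(x';p',q')$.
\end{enumerate}
The first property holds pointwise for the weights $w$. The second follows from \eqref{eq:mlr}, since $w_{p,q}$ is nonincreasing. The third follows from Theorem~\ref{thm:four}, using \eqref{eq:aff} and $w_{p,q}\preceq w_{p',q'}$.

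Let $N=\lceil4(L+1)/\eps\rceil$ and $\eta=\alpha/(10mN)$. We first remove the discontinuities in $x$. For each interior breakpoint $t$ and each $x\in(t,t+\eta)$, let $\widetilde W(x;\cdot)$ interpolate linearly between $W(t;\cdot)$ and $W(t+\eta;\cdot)$. Elsewhere let $\widetilde W=W$. Then $\widetilde W$ is Lipschitz everywhere, with constant $\tilde L=2L+1/\eta$. It satisfies (P1) and (P2). It also satisfies (P3), because the difference of the two sides of (P3) is an alternating bilinear form in $W(x;\cdot)$ and $W(x';\cdot)$.

For $0\le s_0\le\dots\le s_m=1$, write $W_j(x)=\widetilde W(x;s_{j-1},s_j)$ and $\tilde u_j(x)=(x-b_j)W_j(x)$.

\begin{lemma}\label{lem:robust}
If $j<k$ and $b_j\le x\le x'$, then $\tilde u_j(x')-\tilde u_k(x')\le(\tilde u_j(x)-\tilde u_k(x))^+$.
\end{lemma}

\begin{proof}
If $W_k(x)=0$, all four utilities vanish. Otherwise $\lambda=W_k(x')/W_k(x)$ lies in $[0,1]$ by (P2), and $W_j(x')\le\lambda W_j(x)$ by (P3). Using $W_j\le W_k$, we get
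\[
\tilde u_j(x')-\tilde u_k(x')\le(x-b_j)W_j(x')-(x-b_k)W_k(x')\le\lambda\bigl(\tilde u_j(x)-\tilde u_k(x)\bigr).\qedhere
\]
\end{proof}

\subsection{Description and Running Time of the Algorithm}

Let $\eta_j=\eta^{m+1-j}$, and define the perturbed utility
\[
\varphi_j(x;p,q)=(x-b_j)\bigl(\widetilde W(x;p,q)+\eta_j(1+p)\bigr).
\]
This function is at most $2$ and is $(\tilde L+3)$-Lipschitz. For $q\ge b_{j+1}$, the map $p\mapsto\varphi_j(q;p,q)$ increases with slope at least $\alpha\eta^m$. For $q\in[b_{j+1},1]$ and $U\ge0$, define $T_j(q,U)=(p,U')$ by three branches:
\begin{description}
\item[Skip.] If $U\ge\varphi_j(q;q,q)$, then $p=q$ and $U'=U$.
\item[Fail.] If $U\le\varphi_j(q;b_j,q)$, then $p=b_j$ and $U'=0$.
\item[Use.] Otherwise, $p\in(b_j,q)$ is the solution of $\varphi_j(q;p,q)=U$, and $U'=\varphi_j(p;p,q)$.
\end{description}
Given $U$, set $(s_m,U_m)=(1,U)$ and $(s_{j-1},U_{j-1})=T_j(s_j,U_j)$ for $j=m,\dots,1$. This defines a vector $\bm s(U)$ with $s_{j-1}\ge b_j$ for all $j$.

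\begin{lemma}\label{lem:lip}
Each $T_j$ is $\Lambda$-Lipschitz, where $\Lambda=(\tilde L+4)^2/(\alpha\eta^m)$.
\end{lemma}

\begin{proof}
Let $(q,U)$ and $(\bar q,\bar U)$ be at distance $e$, and suppose that they produce $p<\bar p$. If $p=q$, then $\bar p-p\le\bar q-q\le e$. Otherwise $\varphi_j(q;p,q)\ge U$. Since $\bar p>b_j$, we also have $\varphi_j(\bar q;\bar p,\bar q)\le\bar U$. Hence
\[
\alpha\eta^m(\bar p-p)\le\varphi_j(\bar q;\bar p,\bar q)-\varphi_j(\bar q;p,\bar q)\le(\tilde L+4)e .
\]
In all three branches $U'=\varphi_j(p;p,q)+(U-\varphi_j(q;q,q))^+$, and the bound follows.
\end{proof}

Each $T_j$ can be approximated by bisection on $p$, and errors grow by a factor of at most $\Lambda$ per step. So $\bm s(U)$ can be computed to accuracy $\eta/8$ with $\poly(m,\log\Lambda)$ queries. The algorithm has two phases.

\paragraph{Search.} For $U=0$ every step fails, so $s_0=0$. For $U=2$ every step skips, so $s_0=1$. We bisect on $U\in[0,2]$, estimating $s_0(U)$ to accuracy $\eta/8$, and stop when the estimate lies in $[\eta/4,3\eta/4]$. Until then, $s_0\le3\eta/8$ at the left end of the search interval and $s_0\ge5\eta/8$ at its right end. As $s_0(\cdot)$ is $\Lambda^m$-Lipschitz, the search stops after $O(m\log\Lambda)$ rounds. We obtain $U$ such that the exact vector $\bm s=\bm s(U)$ has $0<s_0\le\eta$, and an estimate $\bm s'$ within $\eta$ of $\bm s$.

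\paragraph{Rounding.} Divide each gap between consecutive points of $B\cup\{t_0,\dots,t_r\}$ into $N$ equal intervals. Each of them has length between $10m\eta$ and $1/N$. So each has an interior point, its \emph{representative}, at distance more than $\eta$ from its left endpoint and from all $s'_j$. Assign to the whole interval the bid $b_j$ for which the representative lies in $(s_{j-1},s_j]$. This index can be read off from $\bm s'$. The resulting strategy is monotone, and its jump points $\hat{\bm s}$ are found by inspecting only the intervals that contain some $s'_j$. The algorithm outputs $\hat{\bm s}$.

\subsection{Correctness of the Algorithm}

\begin{lemma}\label{lem:ic}
For the vector $\bm s$ found by the search, every $x\in(s_{j-1},s_j]$ and every $k$ satisfy $\tilde u_k(x)\le\tilde u_j(x)+2m\eta$.
\end{lemma}

\begin{proof}
Once a step fails, all later steps fail and $s_0=0$. Hence no step fails. Write $\varphi_i(z)=\varphi_i(z;s_{i-1},s_i)$. For every $i$ we have $\varphi_i(s_i)\le U_i$ and $\varphi_i(s_{i-1})\le U_{i-1}$, with equalities if $b_i$ is used. If $b_i$ is skipped, then $U_{i-1}=U_i$. For $z\ge b_i$, the perturbation $\varphi_i(z)-\tilde u_i(z)$ lies between $(z-b_i)\eta_i$ and $2\eta_i\le2\eta$.

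Let $k<j$. Go from $k$ to $j$ by repeatedly passing from an index $i$ to the next used index $i'$. At $z=s_i=s_{i'-1}$ we have $\varphi_i(z)\le U_i=U_{i'-1}=\varphi_{i'}(z)$. Since $z\ge b_{i'}$, this gives $\tilde u_i(z)-\tilde u_{i'}(z)\le2\eta$. As $z\le x$, Lemma~\ref{lem:robust} gives the same bound at $x$. Summing over the steps proves the claim.

Let $k>j$. If $x\le b_k+2\eta$, then $\tilde u_k(x)\le2\eta$ and $\tilde u_j(x)\ge0$. Otherwise, go from $k$ to $j$ by repeatedly passing from an index $i'$ to the previous used index $i$. At $z=s_i=s_{i'-1}\ge x$ we have $\varphi_{i'}(z)\le U_{i'-1}=U_i=\varphi_i(z)$. The perturbation of bid $b_{i'}$ at $z$ exceeds $2\eta\,\eta_{i'}\ge2\eta_i$, so $\tilde u_i(z)>\tilde u_{i'}(z)$. Lemma~\ref{lem:robust} now forces $\tilde u_i(x)>\tilde u_{i'}(x)$. Hence $\tilde u_j(x)>\tilde u_k(x)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:apv}]
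The running time was bounded above. A representative exceeds the bid assigned to it, and all bids are endpoints of rounding intervals. So $\hat{\bm s}$ does not overbid. Every $\hat s_j$ is within $1/N$ of $s_j$. Every signal is within $1/N$ of its representative, which lies in the same cell and at which $\widetilde W=W$. Utilities are $(L+1)$-Lipschitz within a cell. By Lemma~\ref{lem:ic}, the regret at any signal is therefore at most $2m\eta+2(L+1)/N\le\eps$.
\end{proof}

\section{Hardness without Affiliation}\label{sec:hard}

An instance now consists of a finite list of piecewise-constant densities $f_\theta$ and a distribution over $\theta$. Given $\theta$, the private values of two bidders are i.i.d.\ with density $f_\theta$. Equilibria need not be monotone, so strategies are output as explicit step functions. We call $B$ \emph{$\eps$-dense} if it meets every closed subinterval of $[0,1]$ of length $\eps$.

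\begin{theorem}\label{thm:hard}
There is a constant $\eps>0$ with the following property. Let $B$ be $[0,1]$, or any finite $\eps$-dense set of rationals containing $0$. Then computing an $\eps$-BNE for two bidders with conditionally i.i.d.\ private values is PPAD-complete. The hardness also holds under any other tie-breaking rule that allocates the item with probabilities depending on the tied bid and on the bidders' identities.
\end{theorem}

\paragraph{High-level Overview.} Each variable of a circuit is represented by three types, of classes $1$, $2$ and $3$. They have value about $1$ and choose between a low bid near $0$ and a high bid near $1-\rho$, for a small $\rho$. At either level, the higher class wins. Hence a low bid by a neighbour of a lower class makes bidding low more attractive, with weight about $1$. A low bid by a neighbour of a higher class makes bidding \emph{high} more attractive, but only with weight $\rho$. The second effect gives negation, and the gap between the two weights lets a bit travel around the cycle of classes $1\to2\to3\to1$ without decaying.

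\subsection{Description of the Reduction}

An instance of \textsc{Pure-Circuit} has variables with values in $\{0,1,\bot\}$, each of which is the output of exactly one gate. The values $0$ and $1$ are called \emph{pure}. A NOT gate must negate a pure input. A NOR gate must output $0$ if one of its two inputs is $1$, and $1$ if both are $0$. A PURIFY gate has one input and two outputs. At least one output must be pure, and both must equal the input if the input is pure.

\begin{theorem}[{\citealp[Corollary~2.3]{DFHM24}}]
Finding an assignment that satisfies all gates is PPAD-complete, even if every variable feeds into at most two variables.
\end{theorem}

We give each variable $g$ a set of inputs $\mathrm{in}(g)$ and a threshold $\vartheta_g$. The output of a NOT or NOR gate gets the inputs of that gate and threshold $1/2$. For a PURIFY gate with input $e$ and outputs $g,g'$, we add variables $\hat g,\hat g'$ with input $e$ and thresholds $1/4$ and $3/4$ respectively. Then $g$ gets input $\hat g$ and $g'$ gets input $\hat g'$, both with threshold $1/2$. Every variable has at most two inputs and is an input of at most two variables.

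\paragraph{Constants.} We fix a small rational $\tau>0$ and then a large integer $R$, both independent of the circuit. Put
\[
\rho=\tau^3,\qquad h=1-\rho,\qquad\delta=R^{-4},\qquad\eps=\delta^5 .
\]
The notation $O(\cdot)$ hides absolute constants. The notation $o(1)$ denotes a quantity that tends to $0$ as $R\to\infty$ for fixed $\tau$, uniformly over all circuits, bidding spaces and equilibria.

\paragraph{Types.} There are two \emph{anchor} types $\tL$ and $\tH$, with nominal values $0$ and $h$. For each variable $g$ there are three \emph{active} types $g_1,g_2,g_3$ with nominal value $1$, where $g_c$ has \emph{class} $c$. For an active type $x$ of class $c$, define $z_x$ and $z'_x$ by
\[
z_x=R^{4-c},\qquad\rho\,(z_x+z'_x)=z_x+\kappa_x,\qquad\text{where}\quad\kappa_{g_1}=-\tau^4\vartheta_g,\quad\kappa_{g_2}=\tfrac{\tau^2}{2},\quad\kappa_{g_3}=\tfrac12 .
\]

\paragraph{The prior.} Let $\one_t$ be the unit vector of type $t$. Start with the matrix $\sum\bm\omega\bm\omega^\top$, where $\bm\omega$ ranges over
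\[
\one_{g_2}+\one_{g_3},\qquad\tau(\one_{g_1}+\one_{g_2}),\qquad\one_{e_3}+\tau\one_{g_1},\qquad\tau\one_x+\tfrac{z_x}{\tau}\one_\tL,\qquad\tau\one_x+\tfrac{z'_x}{\tau}\one_\tH,
\]
for all variables $g$, all $e\in\mathrm{in}(g)$ and all active $x$. Add $1/\tau$ to the diagonal entry of every type of class $3$. Then increase the diagonal entries of $\tL$ and $\tH$ until each is at least a $1-\eps$ fraction of its row sum. Call the result $M$.

The bidders' types $(t,t')$ are drawn with probability proportional to $M_{tt'}$. We choose pairwise disjoint intervals $I_t\subset[0,1]$, each within $\eps$ of the nominal value $v_t$. A bidder of type $t$ draws her value uniformly from $I_t$, independently.

These values are conditionally i.i.d. Indeed, $M=\sum_\theta\lambda_\theta\bm\omega_\theta\bm\omega_\theta^\top$ with nonnegative rational $\lambda_\theta$ and $\bm\omega_\theta$. So we may draw $\theta$ with probability proportional to $\lambda_\theta\|\bm\omega_\theta\|_1^2$, and then draw both types independently from $\bm\omega_\theta/\|\bm\omega_\theta\|_1$. The instance has polynomial size.

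For active types, the nonzero entries of $M$ are, up to symmetry, $M_{x\tL}=z_x$, $M_{x\tH}=z'_x$ and
\begin{equation}\label{eq:M}
\begin{gathered}
M_{g_1g_2}=\tau^2,\qquad M_{g_2g_3}=1,\qquad M_{e_3g_1}=\tau\quad(e\in\mathrm{in}(g)),\\
\tau^2\le M_{g_1g_1}\le5\tau^2,\qquad1\le M_{g_2g_2}\le2,\qquad1/\tau\le M_{g_3g_3}\le1/\tau+4 .
\end{gathered}
\end{equation}
In particular, each active type has total weight at most $2/\tau$ on active types.

\subsection{Correctness of the Reduction}

Fix an $\eps$-BNE. Each type of each bidder has a random bid, and the bids are independent given the types. For bidder $i\in\{1,2\}$, with opponent $-i$, define
\[
U^i_t(b)=(v_t-b)\sum_{t'}M_{tt'}\Pr[\,b\text{ wins against type }t'\text{ of bidder }{-i}\,],\qquad\pi^i_t=\sup_{b\in B}U^i_t(b).
\]
Let $M_t=\sum_{t'}M_{tt'}$. We discard the null set of values at which the equilibrium condition fails, and call the remaining bids \emph{played}. Every bid $b$ played by type $t$ of bidder $i$ satisfies
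\begin{equation}\label{eq:played}
U^i_t(b)\ge\pi^i_t-O(\eps)M_t .
\end{equation}
By a bid \emph{just above} $b$ we mean a bid in $B\cap(b,b+2\eps]$. The first lemma is a robust form of the classical Bertrand argument.

\begin{lemma}[Anchors]\label{lem:anchor}
Each anchor type of each bidder bids within $\delta$ of its nominal value with probability at least $1-2\delta$.
\end{lemma}

\begin{proof}
An anchor meets its own type with probability at least $1-\eps$. So its played bids are $O(\eps)$-optimal in the auction between the two copies of this type, both of nominal value $v$. We argue within that auction.

A played bid above $v+\delta$ wins with probability $O(\eps/\delta)$. If some bid exceeds $v+\delta$, then the winning bid does. So this event has probability $O(\eps/\delta)\le\delta$.

Now let $v=h$, and suppose that bidder $1$, say, bids below $h-\delta$ with probability more than $\delta$. Then bidder $2$ can earn $\delta^2/2$. So each of her played bids earns at least $\delta^2/3$, and is thus at most $h-\delta^2/3$. Bidder $1$ can bid just above this amount. Hence every played bid of either bidder earns at least $\zeta=\delta^2/4$, and wins with probability at least $\zeta$.

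Let $b_0$ be the infimum of all played bids, and suppose that it is the infimum for bidder $i$. Her played bids arbitrarily close to $b_0$ win with probability at least $\zeta$, so bidder $-i$ bids exactly $b_0$ with probability at least $\zeta$. That bid also wins with probability at least $\zeta$, so bidder $i$ has such an atom too. One of the two wins a tie at $b_0$ with probability at most $1/2$. By bidding just above $b_0$ she gains at least $\zeta^2/2-2\eps$. This contradicts $O(\eps)$-optimality, since $\eps=\delta^5$.
\end{proof}

For $c=0,1,2,3$, let $\Delta_c=4R^{c-4}/\tau$. Then $\eps\le\delta\le\Delta_0\le\dots\le\Delta_3=o(1)$, and for every active type $x$ of class $c$,
\begin{equation}\label{eq:cheap}
M_x\,\Delta_{c-1}=o(1).
\end{equation}
Thus raising a bid by $O(\Delta_{c-1})$ costs $x$ only $o(1)$. The errors in \eqref{eq:played} and in Lemma~\ref{lem:anchor} also contribute only $o(1)$ to its payoffs.

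\begin{lemma}[Two Levels]\label{lem:levels}
Let $x$ be active, of class $c$. Then $\pi^i_x\ge z_x-o(1)$, and every played bid of $x$ is either \emph{low}, meaning in $[0,\Delta_c]$, or \emph{high}, meaning in $[h-\delta,h+\Delta_c]$.
\end{lemma}

\begin{proof}
A bid just above $\delta$ earns at least $z_x-o(1)$. A bid $b<h-\delta$ earns at most $(1-b)z_x+2/\tau+o(1)$. A bid $b\ge h$ earns at most $(1-b)(z_x+z'_x)+2/\tau\le z_x+1-(b-h)z_x+2/\tau$. The claim follows from \eqref{eq:played} and $\Delta_cz_x=4/\tau$.
\end{proof}

Let $a^i_x$ be the probability that type $x$ of bidder $i$ bids low. For active types, write $y<x$ if $y$ has a lower class than $x$, and $y\ge x$ otherwise. Define
\[
\Lo^i_x=z_x+\sum_{y<x}M_{xy}\,a^{-i}_y,\qquad
\Hi^i_x=\rho\Bigl(z_x+z'_x+\sum_{y<x}M_{xy}+\sum_{y\ge x}M_{xy}\,a^{-i}_y\Bigr).
\]
These would be the payoffs of the two levels if, within a level, $x$ always beat the anchors and the lower classes and always lost to the rest. The next lemma shows that they govern the equilibrium.

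\begin{lemma}[Induced Priorities]\label{lem:priority}
Let $x$ be active and let $D^i_x=\Lo^i_x-\Hi^i_x$. If $D^i_x\ge\tau^5$ for both $i$, then $a^i_x\ge1-\tau$ for both $i$. If $D^i_x\le-\tau^5$ for both $i$, then $a^i_x\le\tau$ for both $i$.
\end{lemma}

\begin{proof}
Let $x$ have class $c$. Consider bids just above $\Delta_{c-1}$ and just above $h+\Delta_{c-1}$. By Lemmas~\ref{lem:anchor} and~\ref{lem:levels} and by \eqref{eq:cheap}, they show that
\begin{equation}\label{eq:lower}
\pi^i_x\ge\max\{\Lo^i_x,\Hi^i_x\}-o(1)\qquad\text{for both }i.
\end{equation}

Next, let type $x$ of bidder $i$ meet a type $y\ge x$ of bidder $-i$, with $M_{xy}>0$. Either $y$ has a higher class or $y=x$. In the first case, an \emph{upset} is the event that both bid at the same level and $x$ wins. In the second case, it is the event that the bids are equal and bidder $i$ wins. Let $c'$ be the class of $y$, and let $y$ replace each of its bids $b$ by a bid just above $b+2\Delta_{c'-1}$. By \eqref{eq:cheap}, this costs $o(1)$. It keeps all wins, and it turns every upset into a win worth at least $\rho/2$. Since $M_{xy}\ge\tau^2$, inequality \eqref{eq:played} implies that an upset has probability $o(1)$. Choose a positive $\xi=o(1)$ such that all these probabilities are at most $\xi^2$.

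Now fix a level that type $x$ of some bidder chooses with probability more than $\tau$. Let $\nu^i$ be the law of the bid of type $x$ of bidder $i$, restricted to this level, and let $\nu=\nu^1+\nu^2$. Let $b^*$ be the least number with $\nu([0,b^*])\ge2\xi$. Then $\nu([0,b^*))\le2\xi$, and $\nu^i([0,b^*])\ge\xi$ for some $i$.

Condition on the event that type $x$ of this bidder $i$ places a bid at this level that is at most $b^*$. Each upset then has probability at most $\xi$. So, for each $y\ge x$ with $M_{xy}>0$, she beats a bid of $y$ at the same level with probability at most $3\xi$. Her conditional expected payoff is therefore at most $\Lo^i_x+o(1)$ if the level is low, and at most $\Hi^i_x+o(1)$ if it is high. By \eqref{eq:played}, the same bound holds for $\pi^i_x$. Comparing with \eqref{eq:lower}, we get $D^i_x\ge-o(1)$ in the first case and $D^i_x\le o(1)$ in the second. This is the contrapositive of the lemma.
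\end{proof}

Lemma~\ref{lem:priority} needs both bidders to face similar inputs. The large diagonal entries of class $3$ ensure this.

\begin{lemma}[Agreement]\label{lem:agree}
If $x$ has class $3$, then $|a^1_x-a^2_x|\le4\tau$.
\end{lemma}

\begin{proof}
Suppose that $a^2_x>a^1_x$. Let $\bar b\le\Delta_3$ be the supremum of the low bids played by type $x$ of bidder $2$. The weight of $x$ on the other active types is at most $2$. Taking played bids that approach $\bar b$, we obtain
\[
\pi^2_x\le(1-\bar b)z_x+M_{xx}a^1_x+2+o(1).
\]
Bidder $1$ can bid just above $\max\{\bar b,\delta\}$, so
\[
\pi^1_x\ge(1-\bar b)z_x+M_{xx}a^2_x-o(1).
\]
Since $a^1_x<1$, bidder $1$ plays some high bid. Hence $\pi^1_x\le\rho(z_x+z'_x+2/\tau)+o(1)\le z_x+1$. By Lemma~\ref{lem:levels}, $\pi^2_x\ge z_x-o(1)$. Together these give $M_{xx}(a^2_x-a^1_x)\le3+o(1)$, and $M_{xx}\ge1/\tau$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
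Assign to variable $g$ the value $1$ if $a^i_{g_3}\ge1-\tau$ for both $i$, the value $0$ if $a^i_{g_3}\le\tau$ for both $i$, and $\bot$ otherwise. By definition,
\[
D^i_x=-\kappa_x+\sum_{y<x}M_{xy}(a^{-i}_y-\rho)-\rho\sum_{y\ge x}M_{xy}a^{-i}_y .
\]
Let $\Sigma^i_g=\sum_{e\in\mathrm{in}(g)}a^i_{e_3}$. Substituting \eqref{eq:M} and $\rho=\tau^3$ gives
\begin{align*}
D^i_{g_1}&=\tau^4\bigl(\vartheta_g-\Sigma^{-i}_g+O(\tau)\bigr),\\
D^i_{g_2}&=\tau^2\bigl(a^{-i}_{g_1}-\tfrac12+O(\tau)\bigr),\\
D^i_{g_3}&=a^{-i}_{g_2}-\tfrac12+O(\tau).
\end{align*}
Apply Lemma~\ref{lem:priority} to $g_1$, $g_2$ and $g_3$ in turn. For small $\tau$ we conclude:
\begin{itemize}
\item if $\Sigma^i_g\le\vartheta_g-1/8$ for both $i$, then $g=1$;
\item if $\Sigma^i_g\ge\vartheta_g+1/8$ for both $i$, then $g=0$.
\end{itemize}
So all NOT and NOR gates are satisfied, and each PURIFY gate copies a pure input to both outputs. Consider a PURIFY gate with an arbitrary input $e$. If $a^1_{e_3}\ge1/2$, then $a^i_{e_3}\ge3/8$ for both $i$ by Lemma~\ref{lem:agree}. Thus $\hat g=0$ and $g=1$. Otherwise $a^i_{e_3}\le5/8$ for both $i$, so $\hat g'=1$ and $g'=0$. The assignment therefore solves the \textsc{Pure-Circuit} instance, and it can be computed from the strategies in polynomial time. We did not use that ties are broken uniformly.

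For membership, cut the value space into intervals of length at most $\eps/8$ on which all densities are constant. If $B=[0,1]$, restrict the bids to a grid of mesh at most $\eps/4$ containing $0$ and $1$. Rounding a profitable bid up to this grid loses at most $\eps/4$. Create one player for each bidder and each interval of positive probability, with the midpoint as its value. This is a polymatrix game, and finding an $\eps/4$-well-supported equilibrium of it is in PPAD \citep{DGP09}. Splitting each interval in proportion to its mixed strategy gives an $\eps$-BNE.
\end{proof}

\begin{remark}
The proof uses only \eqref{eq:played}, so it also covers the model of \citet{CCCPS26}, with discrete values and mixed strategies. Take each $I_t$ to be a single point. In a mixed $\eps^2$-equilibrium, each type puts mass at most $\eps$ on bids that are not $\eps$-optimal. Moving this mass to an optimal bid changes all conditional payoffs by $O(\eps)$, which gives \eqref{eq:played}.
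\end{remark}

\section{High Precision with Continuous Bids}\label{sec:sharp}

We finally show that Theorem~\ref{thm:apv} has no analogue for the CCFPA, even for i.i.d.\ values, unless $\mathrm{P}=\mathrm{P}^{\#\mathrm{P}}$. We use the white-box setting of \citet{FGHK26}. The cdf $F$ is given by a circuit with gates $+,-,\times,\max,\min,>$ and rational constants, with logarithmically many multiplications on each path. Equilibria are symmetric, monotone and non-overbidding, and the equilibrium condition holds at every value. The proof adapts the classical hardness of integration \citep{F84}.

\begin{theorem}\label{thm:sharp}
Given such a circuit and $\eps$ in binary, it is \#P-hard to compute the bid $\beta(1)$ of some $\eps$-BNE $\beta$ of the i.i.d.\ CCFPA to within $\eps$. This holds for two bidders and densities in $[1/2,3/2]$.
\end{theorem}

\begin{proof}
Let $C$ be a Boolean circuit on $k$ bits with $\#C$ satisfying assignments, and let $N=2^k$. For $x=(z+\lambda)/N$, with $z\in\{0,\dots,N-1\}$ and $\lambda\in[0,1]$, put
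\[
F(x)=x+\frac{\min\{\lambda,\,1-\lambda,\,C(z)\}}{2N}.
\]
The number $\lambda$ and the bits of $z$ are obtained from $x$ by additions, subtractions and comparisons, so one multiplication suffices. The density lies in $[1/2,3/2]$, and $\int_0^1F=1/2+\#C/(8N^2)$.

Let $Q(x)$ be the winning probability of $\beta(x)$, and let $U(x)=(x-\beta(x))Q(x)$. Since $\beta$ does not overbid, the bid $x/2$ earns at least $x^2/8$. So for $x\ge4\eps^{1/4}$ we have $x-\beta(x)\ge U(x)\ge\sqrt\eps$. For such $x$, the bid $\beta(x)$ ties with probability at most $2\sqrt\eps$, as otherwise a slightly higher bid gains more than $\eps$. By monotonicity, $|Q(x)-F(x)|\le2\sqrt\eps$.

For $x<x'$, the equilibrium conditions give
\[
(x'-x)Q(x)-\eps\le U(x')-U(x)\le(x'-x)Q(x')+\eps .
\]
Summing over a uniform grid of mesh $\Theta(\sqrt\eps)$ and using $U(0)=0$, we get $U(1)=\int_0^1F+O(\eps^{1/4})$. Since $Q(1)\ge1-2\sqrt\eps$, it follows that $\beta(1)=1/2-\#C/(8N^2)+O(\eps^{1/4})$. This determines $\#C$ when $\eps$ is a small constant times $N^{-8}$.
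\end{proof}

\section{Conclusion and Future Work}

Under affiliation, symmetric first-price auctions admit an FPTAS for any number of bidders, even with interdependent values. Without it, they admit no PTAS even for two bidders with conditionally i.i.d.\ private values, unless PPAD can be solved in polynomial time. Both statements hold for discrete and for continuous bids.

Two questions remain. First, we do not know whether the Milgrom--Weber CFPA with interdependent values can be solved in time polynomial in $\log(1/\eps)$. The search of Section~\ref{sec:apv} does not apply, because winning more ties can lower a bidder's utility. Second, the constant in Theorem~\ref{thm:hard} is very small, and it would be interesting to find the best approximation achievable in polynomial time for two correlated bidders.

\end{document}
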